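\documentclass[12pt,a4paper,oneside,DIV=12]{scrartcl}
\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Remark}{Remark}
\newtheorem{Definition}{Definition}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\rme{\mathrm{e}}
\def\rmi{\mathrm{i}}
\def\eps{\varepsilon}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cN{\mathcal{N}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\fL{\mathfrak{L}}
\def\fm{\mathfrak{m}}
\def\bL{\mathbf{L}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\diag}{diag}

\title{Stable self-similar collapse in high-dimensional focusing Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
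\noindent Above the mass-critical exponent, the focusing \emph{nonlinear Schr\"odinger} equation is expected to collapse self-similarly for an open set of initial data. So far this has been proved only for exponents very close to the critical one. We prove it for every odd power, in particular for the cubic equation, in all sufficiently high space dimensions and without any symmetry assumption on the data. The profile bifurcates from an explicit family that exists in the limit of infinite dimension. A \emph{Melnikov} function, read off from a pole of this family, selects the frequency and also fixes the sign of the critical radial eigenvalue. The critical non-radial eigenvalue turns out to be negative at second order in the inverse dimension. The proof uses no computer assistance.
\end{abstract}

\section{Introduction}\label{sec:intro}
Wave packets in nonlinear optical media, plasmas and attractive condensates can concentrate at a point in finite time~\cite{SS}. The basic model for this collapse is the focusing \emph{nonlinear Schr\"odinger} equation
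\begin{equation}\label{NLS}\tag{NLS}
\rmi\partial_t u+\Delta u+|u|^{p-1}u=0,\qquad x\in\R^d .
\end{equation}
Throughout, $p\ge3$ is an odd integer and $\sigma\coloneqq 1/(p-1)$. The scaling-critical Sobolev exponent is $s_c=d/2-2\sigma$. For $s_c\ge0$ the virial identity produces singularities~\cite{Gl}, but it does not describe them.

\medskip
Simulations going back to the 1980s~\cite{MPSS,SS} indicate that in the mass-supercritical case $s_c>0$ collapse typically follows a self-similar solution
\begin{equation}\label{eq:ansatz}
u(t,x)=(T-t)^{-\nu}\,W\!\left(\frac{x}{\sqrt{T-t}}\right),\qquad \nu=\sigma+\rmi\omega,
\end{equation}
with \emph{profile} $W$ and \emph{frequency} $\omega\in\R$. It is a long-standing conjecture that there is such a solution which attracts an open set of initial data. See~\cite{Li,DF} for formulations with $s_c<1$, and~\cite{YRZ} for radial simulations that include $s_c>1$.

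The conjecture has been verified only for $0<s_c\ll1$. In that regime Merle, Rapha\"el and Szeftel~\cite{MRS} found an open set of data with the self-similar rate, Bahri, Martel and Rapha\"el~\cite{BMR} constructed the profiles, and Z.~Li~\cite{Li,Li2} proved their stability. Beyond it, computer-assisted proofs give profiles for $d=p=3$~\cite{DS,DF}, for $d=3$ and $p$ near $3$~\cite{DL}, and for $(d,p)=(1,5.6)$~\cite{DF}. These are known to be stable up to a finite but undetermined codimension~\cite{Li}. For $s_c>1$ the available descriptions of focusing collapse are not self-similar. They concern rings, which are stable among radial data~\cite{RS}, and the concentration of stationary states~\cite{MRR,XLi}. For the \emph{defocusing} equation, singularities were found in~\cite{MRRS}. Self-similar ones were obtained recently in~\cite{BCGS} and~\cite{OAI}, and the latter are stable, for $d=12$ and large $p$.

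\medskip
The main result here is that the conjecture holds for every odd $p\ge 3$ in all dimensions $d\ge d_0(p)$. We construct a smooth radial profile (Theorem~\ref{thm:profile}) and show that its only non-decaying modes come from symmetries (Theorem~\ref{thm:spectral}). It follows that all nearby data, radial or not, collapse self-similarly with this profile (Theorem~\ref{thm:nonlinear}). These data include a non-empty open subset of a Sobolev space and smooth functions of compact support.

Sorted by the degree $\ell$ of the spherical harmonics, the linearization has the following eigenvalues on the right of, or close to, the imaginary axis:
\begin{itemize}
\item `radial' ($\ell=0$): the symmetry eigenvalues $0$ and $1$, and a slow eigenvalue asymptotic to $-\frac{2p(p+2)}{p^2-1}\,d^{-1}$,
\item `dipolar' ($\ell=1$): the translation eigenvalue $1/2$,
\item `quadrupolar' ($\ell=2$): a slow eigenvalue asymptotic to $-\frac{4p(p+1)}{(p-1)^2}\,d^{-2}$.
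\end{itemize}
This appears to be the first proof of stable self-similar collapse for~\eqref{NLS} outside the slightly supercritical regime, and the first with $s_c>1$. The threshold $d_0(p)$ is not explicit, and the stability problem for $d=p=3$ remains open.

\medskip
The approach is taken from the study of magnetic domain walls by Siemer, Ovsyannikov and Rademacher~\cite{SOR}. They write the ODE for a relative equilibrium as a complex Riccati equation for a logarithmic derivative, a device also used in~\cite{vSH}, and they distinguish \emph{flat} tails from oscillatory \emph{non-flat} ones. They then perturb an explicit family and decide which parameters give flat solutions by Melnikov integrals, which are evaluated at a pole of the explicit solution. We apply this scheme to~\eqref{eq:ansatz}, a relative equilibrium with respect to scaling and phase rotation.

The explicit family comes from the limit $d\to\infty$, a limit familiar from general relativity~\cite{EH}. Its members have the same shape as the Ginzburg--Landau profile of~\cite{MZ}. The passage from spectral to nonlinear stability follows known lines, namely dissipativity up to a compact operator and adjustment of the symmetry parameters, cf.~\cite{MRRS,Li,BCGS}.

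\medskip
In \S\ref{sec:model} we derive the coherent structure ODE and introduce a function space in which $d\to\infty$ is a regular limit. Section~\ref{sec:profiles} treats the explicit family and its perturbation. The stability theorems are stated in \S\ref{sec:stability} and proved in Appendices~\ref{app:spectral} and~\ref{app:nonlinear}. Open questions are collected in \S\ref{sec:discussion}.

\section{Model equations and coherent structure form}\label{sec:model}
Put $\cN(u)=|u|^{p-1}u$ and
\[
u(t,x)=(T-t)^{-\nu}U(\tau,y),\qquad \tau=\log\frac{T}{T-t},\qquad y=\frac{x}{\sqrt{T-t}}.
\]
Then~\eqref{NLS} becomes
\begin{equation}\label{eq:similarity}
\partial_\tau U=\rmi\Delta U-\tfrac12\,y\cdot\nabla U-\nu U+\rmi\,\cN(U),
\end{equation}
and profiles are the equilibria of~\eqref{eq:similarity}.

\subsection{Coherent structure ODE}
We regard radial functions as functions of $s$, where
\[
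s\coloneqq\frac{|y|^2}{2d},\qquad \eps\coloneqq\frac2d,\qquad
\cD_{\eps,\rho}\coloneqq\rmi\eps s\,\partial_s^2+(\rmi\rho-s)\,\partial_s .
\]
If $P$ is a harmonic polynomial, homogeneous of degree $\ell$, then
\begin{equation}\label{eq:sector}
\big(\rmi\Delta-\tfrac12y\cdot\nabla\big)(Pf)=P\,\big(\cD_{\eps,1+\ell\eps}-\tfrac\ell2\big)f\qquad\text{for } f=f(s).
\end{equation}
Moreover, $\cD_{\eps,1+\ell\eps}$ is the radial part of $\rmi\Delta-\frac12y\cdot\nabla$ in $\R^{d+2\ell}$, still with $s=|y|^2/(2d)$. Radial profiles solve the \emph{coherent structure ODE}
\begin{equation}\label{eq:ODE}
\cD_{\eps,1}W-\nu W+\rmi\,\cN(W)=0 .
\end{equation}
As in~\cite{SOR}, the coordinates $z=W'/W$ and $N=|W|^{p-1}$ remove the phase and give a Riccati system,
\begin{equation}\label{eq:riccati}
\rmi\eps s\,(z'+z^2)+(\rmi-s)z-\nu+\rmi N=0,\qquad N'=(p-1)N\Re z .
\end{equation}
At $s=\infty$ the first equation reduces to $z'=-z^2-\rmi z/\eps$, for which $z=0$ is a center. The rotation around it corresponds to a tail with the factor $\rme^{-\rmi|y|^2/4}$, whose high derivatives are unbounded.

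\begin{Definition}
A smooth profile that tends to zero at infinity is \emph{flat} if all its derivatives with respect to $y$ are bounded.
\end{Definition}

\subsection{Function spaces and asymptotic operator}
We look for profiles among superpositions of Gaussians. Let $\cA$ be the space of functions
\[
f(s)=\int_0^\infty\rme^{-ks}\tilde f(k)\,dk,\qquad \|f\|_\cA\coloneqq\int_0^\infty\rme^{k/2}|\tilde f(k)|\,dk<\infty,
\]
and let $\cA_1$ be defined in the same way with the weight $(1+k)\rme^{k/2}$. Elements of $\cA$ are holomorphic for $\Re s>-1/2$. The space $\cA$ is a Banach algebra with the isometric involution $f^*(s)=\overline{f(\bar s)}$, and $\cN(f)=f^{(p+1)/2}(f^*)^{(p-1)/2}$ is a polynomial map on it. Since
\[
(s+a)^{-\mu}=\frac1{\Gamma(\mu)}\int_0^\infty k^{\mu-1}\rme^{-ak}\rme^{-ks}\,dk,
\]
the functions $(s+a)^{-\mu}\log^j(s+a)$ belong to $\cA$ for $a>1/2$, $\Re\mu>0$, $j\ge0$, and they depend smoothly on $a$ and $\mu$.

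\begin{Lemma}\label{lem:resolvent}
Let $c$ range over a compact subset of $\{\Re c>0\}$, let $\rho\in\C$ with $|\rho-1|\le1/8$, and let $\eps\ge0$ be small. For each $g\in\cA$ the equation $(c-\cD_{\eps,\rho})v=g$ has a unique solution $v=R_\eps g\in\cA$, and $sv'\in\cA$. The operator $R_\eps:\cA\to\cA_1$ is uniformly bounded and holomorphic in $(c,\rho)$. As $\eps\to0$ we have $\|R_\eps-R_0\|_{\cA\to\cA}\to0$, uniformly in $(c,\rho)$.
\end{Lemma}

\begin{proof}
With $\phi=k(1+\rmi\eps k)\tilde v$ we have $\cD_{\eps,\rho}v=\int\rme^{-ks}(s\phi-\rmi\rho k\tilde v)\,dk$. So the equation is equivalent to $\phi(0)=0$ and
\[
\phi'=(c+\rmi\rho k)\tilde v-\tilde g=\Big(\frac ck+\frac{\rmi b}{1+\rmi\eps k}\Big)\phi-\tilde g,\qquad b\coloneqq\rho-\eps c .
\]
For small $\eps$ we have $|b-1|\le1/4$, and therefore $\Re\frac{\rmi b}{1+\rmi\eps k}\ge-\frac14$. A non-zero homogeneous solution thus decays no faster than $\rme^{-k/4}$, which proves uniqueness. A solution is given by $\tilde v(k)=\int_k^\infty K_\eps(k,k')\tilde g(k')\,dk'$ with
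\[
K_\eps(k,k')=\frac{(k/k')^c}{k(1+\rmi\eps k)}\exp\Big(-\int_k^{k'}\frac{\rmi b\,dt}{1+\rmi\eps t}\Big),
\]
and $\phi(0)=0$ holds by dominated convergence. The kernel is holomorphic in $(c,\rho)$ and satisfies
\begin{equation}\label{eq:kernel}
\rme^{(k-k')/2}|K_\eps(k,k')|\le k^{-1}(k/k')^{\Re c}\,\rme^{-(k'-k)/4}.
\end{equation}
Multiplying by $1+k$ and integrating over $0<k<k'$ gives $\|R_\eps\|_{\cA\to\cA_1}\le4+1/\Re c$. The density of $-sv'$ is $(\phi/(1+\rmi\eps k))'$, so $sv'\in\cA$.

The integral of the right side of~\eqref{eq:kernel} over $0<k<k'$ tends to zero as $k'\to\infty$. For bounded $k'$ we have $|K_\eps-K_0|\le o(1)\,k^{-1}(k/k')^{\Re c}$. These two facts give the norm convergence.
\end{proof}

The linearization of~\eqref{eq:ODE} at $W\in\cA$ is only real-linear. We complexify it by identifying $v\in\cA$ with $(v,v^*)\in\cA^2$. With a view to~\eqref{eq:sector} we include the parameter $\rho$ and set
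\[
L_\rho\coloneqq L^0_\rho+\cV,\qquad
L^0_\rho\coloneqq\diag\big(\cD_{\eps,\rho}-\nu,\ \bar\cD_{\eps,\rho}-\bar\nu\big),\qquad
\cV\coloneqq\rmi\begin{pmatrix}V_1&V_2\\-V_2^*&-V_1\end{pmatrix}.
\]
Here $\bar\cD_{\eps,\rho}=-\rmi\eps s\partial_s^2-(\rmi\rho+s)\partial_s$, and
\[
V_1=\tfrac{p+1}2(WW^*)^{(p-1)/2},\qquad V_2=\tfrac{p-1}2W^{(p+1)/2}(W^*)^{(p-3)/2}.
\]
All differential operators are taken with their maximal domains.

\begin{Lemma}\label{lem:continuity}
Let $\lambda$ range over a compact subset of $\{\Re\lambda>-\sigma\}$, let $|\rho-1|\le1/8$, and let $\eps\ge0$ be small. Then $\cV(\lambda-L^0_\rho)^{-1}$ is compact on $\cA^2$. If $(\eps,\omega,W)\to(0,\omega_*,W_*)$ in $\R^2\times\cA$, then $(\lambda-L_\rho)^{-1}$ converges in norm, locally uniformly in $(\lambda,\rho)$ away from the eigenvalues of the limit operator.
\end{Lemma}

\begin{proof}
For $V\in\cA$ we have $Vv=\int V\rme^{-ks}\,\tilde v(k)\,dk$. The map $k\mapsto(1+k)^{-1}\rme^{-k/2}V\rme^{-ks}$ is continuous from $[0,\infty)$ to $\cA$ and tends to zero at infinity. Hence multiplication by $V$ maps the unit ball of $\cA_1$ into the closed absolutely convex hull of a compact subset of $\cA$. Compactness now follows from Lemma~\ref{lem:resolvent}, which applies to the second component by conjugation. The rest follows from that lemma, the Fredholm alternative and
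\[
\lambda-L_\rho=\big(1-\cV(\lambda-L_\rho^0)^{-1}\big)(\lambda-L^0_\rho).\qedhere
\]
\end{proof}

In particular, the Riesz projections belonging to isolated eigenvalues of the limit operator are norm limits of Riesz projections of $L_\rho$ of the same rank.

\section{Self-similar profiles}\label{sec:profiles}

\subsection{The explicit family}\label{sec:explicit}
For $\eps=0$, system~\eqref{eq:riccati} is solved by $z=-\nu/X$ and $N=\sigma(1+a^2)/X$, where $X\coloneqq s+a$ and $\omega=\sigma a$. This gives the family
\begin{equation}\label{eq:family}
W_a\coloneqq\big(\sigma(1+a^2)\big)^\sigma X^{-\nu},\qquad \nu=\sigma(1+\rmi a),\qquad a>1/2 .
\end{equation}
In this subsection $\eps=0$ and $W=W_a$. The substitution $v=(W_a\psi_1,W_a^*\psi_2)$ turns $L_\rho$ into
\[
\fL\psi=(A-X)\psi'+X^{-1}B\psi
\]
with the constant matrices
\[
A=\begin{pmatrix}a+\rmi\rho&0\\0&a-\rmi\rho\end{pmatrix},\qquad
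B=\frac{\rmi(1+a^2)}2\begin{pmatrix}1&1\\-1&-1\end{pmatrix}-(\rho-1)\begin{pmatrix}\rmi\nu&0\\0&-\rmi\bar\nu\end{pmatrix}.
\]
Kernels and ranges of $\fL-\lambda$ always refer to $v\in\cA^2$. For $c\in\C^2$ and $\eta=\rho-1$ one computes
\begin{align}
(\fL-\mu)(X^{-\mu}c)&=X^{-\mu-1}(B-\mu A)c,\label{eq:monomial}\\
\det(B-\mu A)&=a^2(\mu-\sigma\eta)^2+(\mu\rho+\sigma\eta)^2-(1+a^2)(\mu\rho+\sigma\eta).\label{eq:det}
\end{align}

Now let $\rho=1$, and write $[\zeta]\coloneqq(\zeta,\bar\zeta)\in\C^2$ for $\zeta\in\C$. Then $A[\zeta]=[(a+\rmi)\zeta]$ and $B[\zeta]=(1+a^2)(\Re\zeta)[\rmi]$. The determinant~\eqref{eq:det} equals $(1+a^2)\mu(\mu-1)$, and
\[
B[\rmi]=0,\qquad (B-A)[\nu]=0,\qquad \Ran(B-A)=\C\,A[\rmi]=\ker\fm ,
\]
where $\fm$ is the linear functional on $\C^2$ with $\fm[\zeta]=\Re\frac{\zeta}{a+\rmi}$.

The operator $\fL$ has singular points at $s=\pm\rmi$, inside the half plane in which elements of $\cA$ are holomorphic. This makes the spectral problem algebraic.

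\begin{Lemma}\label{lem:polynomial}
Let $\rho=1$, $\Re\lambda>-\sigma$, $c\in\C^2$, and let $j\ge1$ be an integer. If $\psi$ is holomorphic for $\Re s>-1/2$ and $(\fL-\lambda)\psi=X^{-\lambda-j}c$, then $\psi=X^{-\lambda}\sum_{n\ge0}c_nX^{-n}$ is a finite sum, and
\begin{equation}\label{eq:recursion}
n\,c_n+\big(B-(\lambda+n-1)A\big)c_{n-1}=\delta_{nj}\,c,\qquad n\ge1 .
\end{equation}
\end{Lemma}

\begin{proof}
The function $\varphi=X^\lambda\psi$ solves $(A-X)\varphi'+X^{-1}(B-\lambda A)\varphi=X^{-j}c$. The finite singular points of this system are $X=0$ and $X=a\pm\rmi$, and $\varphi$ is holomorphic at the last two. So $\varphi$ extends to $X\in\C\setminus(-\infty,0]$. In the variable $w=1/X$ the system reads
\[
\varphi_w=(Aw-1)^{-1}\big((B-\lambda A)\varphi-w^{j-1}c\big),
\]
which is regular at $w=0$. Hence $\varphi$ is holomorphic at infinity. Its boundary values on the two sides of the cut agree near infinity, and thus along the whole cut. As $X=0$ is a regular singular point, $\varphi$ has at most a pole there and is a polynomial in $1/X$. Comparing coefficients gives~\eqref{eq:recursion}.
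\end{proof}

\begin{Proposition}\label{prop:limit}
Let $\eps=0$ and $W=W_a$.
\begin{enumerate}
\item[(i)] The only eigenvalues of $L_1$ with $\Re\lambda>-\sigma$ are $0$ and $1$. The eigenvalue $1$ is algebraically simple. The kernel is spanned by $\rmi W_a$, and $L_1\partial_aW_a=\rmi\sigma W_a$, while $\partial_aW_a\notin\Ran L_1$. So $0$ has algebraic multiplicity two.
\item[(ii)] We have $\rmi sW_a''-M(a)\,\partial_aW_a\in\Ran L_1$, with the \emph{Melnikov function}
\begin{equation}\label{eq:melnikov}
M(a)=\frac{\sigma a\,\big(p-(p+2)a^2\big)}{1+a^2}.
\end{equation}
At its zero $a_*\coloneqq\sqrt{p/(p+2)}>1/2$ we have $M'(a_*)=-p(p+2)/(p^2-1)$.
\item[(iii)] For $a=a_*$, the eigenvalue $\mu(\rho)$ of $L_\rho$ with $\mu(1)=1$ satisfies $\mu''(1)=-(1+\sigma)(1+2\sigma)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{Eigenvalues.} Apply Lemma~\ref{lem:polynomial} with $c=0$, and let $c_J$ be the last non-zero coefficient. Then $(B-(\lambda+J)A)c_J=0$, so $\lambda+J\in\{0,1\}$. Since $\sigma<1$, this means $\lambda\in\{0,1\}$. If $\lambda=1$, then $J=0$ and $\psi$ is a multiple of $X^{-1}[\nu]$. If $\lambda=0$, then $J\le1$, $c_1=-Bc_0\in\C[\rmi]$ and $(B-A)c_1=0$. This forces $c_1=0$ and $c_0\in\C[\rmi]$.

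\smallskip
\emph{Ranges.} We claim that for $\lambda\in\{0,1\}$
\begin{equation}\label{eq:range}
X^{-2}c\in\Ran(\fL-\lambda)\iff\fm(c)=0 .
\end{equation}
Apply Lemma~\ref{lem:polynomial} with $j=2-\lambda$. The matrix $B-(\lambda+n)A$ is invertible for $n\ge j$, so $c_n=0$ for $n\ge j$. Then~\eqref{eq:recursion} with $n=j$ gives $c\in\Ran(B-A)$. The converse follows from
\[
(\fL-1)\big(X^{-1}[\rmi]\big)=-X^{-2}A[\rmi]=\fL\big(X^{-1}[\rmi]-(1+a^2)^{-1}[1]\big).
\]
Moreover, $\fL[1]=(1+a^2)X^{-1}[\rmi]$ and $\fL(X^{-1}[\nu])=X^{-1}[\nu]$. Hence $X^{-1}\C^2\subset\Ran\fL$.

Put $\theta=-\log X$. We expand~\eqref{eq:monomial} in $\mu$: to first order at $\mu=0$ for $c=[1]$, to second order at $\mu=0$ for $c=[\rmi]$, and to first order at $\mu=1$ for $c=[\nu]$. This yields
\begin{align*}
\fL(\theta[1])&=[1]+(1+a^2)\,\theta X^{-1}[\rmi]-X^{-1}A[1],\\
\fL\big(\tfrac12\theta^2[\rmi]\big)&=\theta[\rmi]-\theta X^{-1}A[\rmi],\\
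(\fL-1)\big(\theta X^{-1}[\nu]\big)&=X^{-1}[\nu]-X^{-2}A[\nu].
\end{align*}
Since $\fm(A[\nu])=\sigma\neq0$, the last identity and~\eqref{eq:range} show that $X^{-1}[\nu]\notin\Ran(\fL-1)$. So the eigenvalue $1$ is simple.

Next, $\partial_aW_a$ corresponds to $\psi_a=\frac{2\sigma a}{1+a^2}[1]-X^{-1}[\nu]+\sigma\theta[\rmi]$. Modulo $\Ran\fL$, the three identities give
\begin{equation}\label{eq:psia}
\psi_a\equiv\theta X^{-1}\big[-2\sigma a\rmi+\sigma\rmi(a+\rmi)\big]=-\theta X^{-1}[\nu]\equiv-X^{-2}A[\nu].
\end{equation}
By~\eqref{eq:range} this is not in $\Ran\fL$. The relation $L_1\partial_aW_a=\rmi\sigma W_a$ is the derivative of~\eqref{eq:ODE} along the family. This proves (i).

\smallskip
\emph{Melnikov function.} The term $\rmi sW_a''$ corresponds to $(X^{-1}-aX^{-2})[\rmi\nu(\nu+1)]$. Only the double pole contributes, and
\[
\fm[\rmi\nu(\nu+1)]=-\frac{\sigma}{1+a^2}\Re\big((a-\rmi)^2(1+\sigma+\rmi\sigma a)\big)
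=\frac{\sigma\big(1+\sigma-(1+3\sigma)a^2\big)}{1+a^2}.
\]
By~\eqref{eq:range} and~\eqref{eq:psia}, (ii) holds with $M(a)=\frac a\sigma\,\fm[\rmi\nu(\nu+1)]$. This is~\eqref{eq:melnikov}, because $1+\sigma=\sigma p$ and $1+3\sigma=\sigma(p+2)$.

\smallskip
\emph{Dependence on $\rho$.} By~\eqref{eq:monomial}, $\mu(\rho)$ is the root of~\eqref{eq:det} near $1$. At $\mu=1$ the determinant equals
\[
\eta\,\big(1+\sigma-(1+3\sigma)a^2\big)+\eta^2\big(a^2\sigma^2+(1+\sigma)^2\big),
\]
and its $\mu$-derivative at $(\mu,\eta)=(1,0)$ is $1+a^2$. For $a=a_*$ the term linear in $\eta$ vanishes. Thus $\mu'(1)=0$ and
\[
\mu''(1)=-2\,\frac{a_*^2\sigma^2+(1+\sigma)^2}{1+a_*^2}=-(1+\sigma)(1+2\sigma).\qedhere
\]
\end{proof}

\subsection{Profiles in finite dimension}
The simple zero of $M$ selects one member of the family.

\begin{Theorem}\label{thm:profile}
Let $p\ge3$ be odd. For all sufficiently large $d$ there are $\omega\in\R$ and a non-zero solution $W\in\cA$ of~\eqref{eq:ODE}, with $W',sW'\in\cA$. It defines a smooth, radial, flat profile. As $d\to\infty$,
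\[
\omega\to\frac1{p-1}\sqrt{\frac p{p+2}},\qquad \|W-W_{a_*}\|_\cA\to0 .
\]
\end{Theorem}

\begin{proof}
Regard $\cA$ as a real Banach space. For $a$ near $a_*$ put $\nu=\sigma(1+\rmi a)$ and $R_\eps=(\nu-\cD_{\eps,1})^{-1}$. We first solve
\begin{equation}\label{eq:modified}
\cD_{\eps,1}W-\nu W+\rmi\,\cN(W)=\eps\beta\,\partial_aW_a,\qquad W=W_a+\eps R_\eps h,
\end{equation}
for $(h,\beta)\in\cA\times\R$. After division by $\eps$ this reads
\[
\rmi sW_a''-h+\rmi\,\eps^{-1}\big(\cN(W_a+\eps R_\eps h)-\cN(W_a)\big)-\beta\,\partial_aW_a=0 .
\]
By Lemma~\ref{lem:resolvent} and Cauchy's estimate in $c$, the left side and its first derivatives in $(h,\beta,a)$ are continuous up to $\eps=0$. At $\eps=0$ the equation is
\[
\rmi sW_a''+L_1R_0h-\beta\,\partial_aW_a=0 .
\]
By Lemma~\ref{lem:continuity} and Proposition~\ref{prop:limit}, $L_1R_0$ is Fredholm of index zero with one-dimensional kernel, and $\partial_aW_a$ spans a complement of its range. Restrict $h$ to a closed complement of the kernel at $a=a_*$. The implicit function theorem then gives a solution $(h,\beta)(a,\eps)$ which, together with its $a$-derivative, is continuous up to $\eps=0$. Proposition~\ref{prop:limit}(ii) shows that $\beta(a,0)=M(a)$.

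Since $M'(a_*)\neq0$, there is $a_\eps\to a_*$ with $\beta(a_\eps,\eps)=0$, and this solves~\eqref{eq:ODE}. Lemma~\ref{lem:resolvent} gives $W',sW'\in\cA$. Flatness follows because the $y$-derivatives of $\rme^{-k|y|^2/(2d)}$ are bounded by powers of $k$.
\end{proof}

From here on, $L_\rho$ is the linearization at this profile. In view of~\eqref{eq:sector}, the sector of degree $\ell$ is governed by $L_{1+\ell\eps}-\ell/2$.

\begin{Proposition}\label{prop:sectors}
Fix $K>1$ and $\ell_0\ge2$. For sufficiently large $d$ the following holds in $\cA^2$.
\begin{enumerate}
\item[(i)] The only eigenvalues of $L_1$ with $\Re\lambda\ge0$ and $|\lambda|\le K$ are $0$ and $1$. Both are algebraically simple, with eigenfunctions $\rmi W$ and $\nu W+sW'$.
\item[(ii)] For $1\le\ell\le\ell_0$, the operator $L_{1+\ell\eps}$ has no eigenvalue with $\Re\lambda\ge\ell/2$ and $|\lambda|\le K$, except for the algebraically simple eigenvalue $1$ when $\ell=1$. Its eigenfunction is $W'$.
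\end{enumerate}
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:continuity} and Proposition~\ref{prop:limit}(i), all eigenvalues in question lie in the discs of radius $\sigma/2\le1/4$ around $0$ and $1$. These discs carry total multiplicity two and one, respectively.

\smallskip
\emph{The disc around $0$} matters only for $\ell=0$. Let $\Pi_\eps$ be its Riesz projection. Phase invariance gives $L_1(\rmi W)=0$. Differentiating~\eqref{eq:modified} in $a$ at $a_\eps$, where $\beta=0$, gives
\[
L_1\partial_aW=\rmi\sigma W+\eps\,\partial_a\beta\;\partial_aW_a,\qquad \partial_aW=\partial_aW_a+O(\eps).
\]
The vectors $e_1=\rmi W$ and $e_2=\Pi_\eps\partial_aW$ converge to the independent vectors $\rmi W_{a_*}$ and $\partial_aW_a|_{a=a_*}$. So they form a basis of $\Ran\Pi_\eps$, in which $\Pi_\eps\partial_aW_a$ has the coordinates $(o(1),1+o(1))$. In this basis $L_1$ is triangular, with diagonal entries $0$ and
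\[
\eps\,\partial_a\beta\,(1+o(1))=\eps\big(M'(a_*)+o(1)\big)<0 .
\]

\smallskip
\emph{The disc around $1$} matters only for $\ell\le2$. For $\rho$ in a fixed small complex neighborhood of $1$ it contains exactly one eigenvalue $\Lambda_\eps(\rho)$ of $L_\rho$. This eigenvalue is simple, holomorphic in $\rho$, and converges uniformly to $\mu(\rho)$. It is real for real $\rho$, since then $L_\rho$ commutes with $(v_1,v_2)\mapsto(v_2^*,v_1^*)$.

Two of its values are known exactly. Differentiating~\eqref{eq:ansatz} in $T$ gives $L_1(\nu W+sW')=\nu W+sW'$. Differentiating~\eqref{eq:ODE} in $s$ gives $L_{1+\eps}W'=W'$. Both functions lie in $\cA$, and they are non-zero because $W$ is neither a multiple of $s^{-\nu}$ nor constant. Therefore
\[
\Lambda_\eps(1)=\Lambda_\eps(1+\eps)=1 .
\]
By the mean value theorem for second differences, there is $\rho_\eps\in(1,1+2\eps)$ with
\[
\Lambda_\eps(1+2\eps)-1=\eps^2\Lambda_\eps''(\rho_\eps)=\eps^2\big(\mu''(1)+o(1)\big).
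\]
This is negative by Proposition~\ref{prop:limit}(iii), which settles $\ell=2$.
\end{proof}

\begin{Remark}
With $\eps=2/d$, the numbers $\eps M'(a_*)$ and $\eps^2\mu''(1)$ are the two slow eigenvalues listed in \S\ref{sec:intro}. The quadrupolar eigenvalue has no term of first order because $\mu'(1)$ is proportional to $M(a)$.
\end{Remark}

\section{Stability}\label{sec:stability}
We measure perturbations in weighted Wiener algebras. For $f(y)=\int\rme^{\rmi y\cdot\xi}\hat f(\xi)\,d\xi$ put
\[
|f|_n\coloneqq\int|\xi|^n|\hat f(\xi)|\,d\xi,\qquad \|f\|_{\cW^n}\coloneqq|f|_0+|f|_n .
\]
The space $\cW^n$ is a Banach algebra on which $\rme^{\rmi t\Delta}$ is isometric, so~\eqref{NLS} is locally well-posed in it. It contains $\cA$ by~\eqref{eq:embedding} below, and it embeds in $L^\infty$. We now view $W$ as a function of $y\in\R^d$ and let $\bL$ be the linearization of~\eqref{eq:similarity} at $W$.

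\begin{Theorem}\label{thm:spectral}
Let $p\ge3$ be odd. There are $d_0(p)$ and $n_0(p)\ge2$ such that the following holds for $d\ge d_0$ and $n\ge n_0$. The spectrum of $\bL$ on $\cW^n(\R^d)$ in $\{\Re\lambda\ge0\}$ consists of the semisimple eigenvalues $0$, $\frac12$ and $1$. Their eigenspaces are spanned, respectively, by
\[
\rmi W,\qquad \partial_{y_1}W,\dots,\partial_{y_d}W,\qquad \nu W+\tfrac12y\cdot\nabla W .
\]
If $\Pi$ is the spectral projection onto their sum, then $\|\rme^{\tau\bL}(1-\Pi)\|\le C\rme^{-\delta\tau}$ for $\tau\ge0$, with some $C,\delta>0$.
\end{Theorem}

The proof is given in Appendix~\ref{app:spectral}. Its main points are a bound on the unstable eigenvalues that is uniform in $d$, and the fact that the radial parts of the eigenfunctions lie in $\cA^2$.

\begin{Theorem}\label{thm:nonlinear}
Let $p$, $d$, $n$ be as in Theorem~\ref{thm:spectral}. There are $\eta_0,\delta,C>0$ with the following property. If $\eta\coloneqq\|u_0-W\|_{\cW^n}<\eta_0$, then there are $T>0$, $\vartheta\in\R$ and $x_0\in\R^d$ with $|T-1|+|\vartheta|+|x_0|\le C\eta$, such that the solution of~\eqref{NLS} with $u(0)=u_0$ exists on $[0,T)$ and
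\[
\Big\|\rme^{-\rmi\vartheta}(T-t)^{\nu}\,u\big(t,x_0+\sqrt{T-t}\;\cdot\,\big)-W\Big\|_{\cW^n}\le C\eta\,(T-t)^\delta .
\]
\end{Theorem}

This is proved in Appendix~\ref{app:nonlinear}. It applies in particular to data of finite mass and energy.

\begin{Corollary}
Let $p$, $d$, $n$ be as above and let $r>n+d/2$ be an integer. There is a non-empty open subset of $H^r(\R^d)$, containing functions in $C_c^\infty(\R^d)$, such that every solution starting in it belongs to $C([0,T);H^r)$ for some $T<\infty$ and collapses as in Theorem~\ref{thm:nonlinear}. In particular,
\[
\lim_{t\to T}\,(T-t)^{1/(p-1)}\|u(t)\|_{L^\infty}=\|W\|_{L^\infty}>0 .
\]
\end{Corollary}

\begin{proof}
The space $H^r$ embeds continuously in $\cW^n$, and $C_c^\infty$ is dense in $\cW^n$. So the ball in Theorem~\ref{thm:nonlinear} meets $H^r$ in a set of the required kind. By $\|\cN(u)\|_{H^r}\le C\|u\|_{L^\infty}^{p-1}\|u\|_{H^r}$ and Gronwall's inequality, the $H^r$-solution exists as long as it stays bounded. It agrees with the $\cW^n$-solution by uniqueness.
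\end{proof}

\section{Discussion and Outlook}\label{sec:discussion}
We have shown that stable self-similar collapse occurs in~\eqref{NLS} for every odd power once the dimension is large. Existence and radial stability are both decided by the Melnikov function~\eqref{eq:melnikov}. Formally, a solution near the explicit family drifts along it according to $\partial_\tau a=\eps M(a)$, and $a_*$ is the attracting equilibrium of this drift. Non-radial stability is a finer effect. Here the two exact symmetry eigenvalues reduce a second order question to the limit problem.

\medskip
Two restrictions remain. First, $p$ is odd so that the nonlinearity is a polynomial on $\cA$ and $\cW^n$. The formulas of \S\ref{sec:explicit} make sense for all $p>1$, which suggests that this restriction is technical. Second, we have no value for $d_0(p)$. Since $d$ enters~\eqref{eq:ODE} as a continuous parameter, one can ask whether our profile continues to the three-dimensional cubic profile of~\cite{DS,DF} without an eigenvalue crossing the imaginary axis. We have no proof of this.

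\medskip
The explicit family has a counterpart for the complex Ginzburg--Landau equation. It would be interesting to find the parameter region in which the corresponding Melnikov function has an attracting zero.

\section{Appendix}
\subsection{Proof of Theorem~\ref{thm:spectral}}\label{app:spectral}
We work in $\R^D$ with $D=d+2\ell$, $\ell\ge0$, keeping $s=|y|^2/(2d)$ and putting $\rho=D/d=1+\ell\eps$. On pairs of functions in $\cW^n(\R^D)$, whose norms we add, let
\[
\bL^0=\diag\big(\rmi\Delta-\tfrac12y\cdot\nabla-\nu,\ -\rmi\Delta-\tfrac12y\cdot\nabla-\bar\nu\big),\qquad \bL_D=\bL^0+\cV .
\]
Thus $\bL_d$ is the complexification of $\bL$, and $\bL_D$ acts on radial pairs as $L_\rho$.

The Fourier transform of $\rme^{-ks}$ is the probability density of $\sqrt{k/d}\,G$, where $G$ is a standard Gaussian vector in $\R^D$. Hence
\begin{equation}\label{eq:embedding}
|V|_0\le\|V\|_\cA,\qquad |V|_n\le C_n\rho^{n/2}\|V\|_\cA\qquad\text{for }V\in\cA,
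\end{equation}
with $C_n$ independent of $d$ and $D$. By Theorem~\ref{thm:profile} there is $C_0=C_0(p)\ge1$ with $\|V_1\|_\cA+\|V_2\|_\cA\le C_0$ for all large $d$. Using $|\xi+\xi'|^n\le2|\xi|^n+C_n|\xi'|^n$, we get
\begin{equation}\label{eq:product}
|\cV f|_0\le C_0|f|_0,\qquad |\cV f|_n\le2C_0|f|_n+C_n'\rho^{n/2}|f|_0 ,
\end{equation}
where $C_n'$ depends only on $n$ and $p$. We fix an integer $n_0>6C_0$.

The first component of $S(\tau)=\rme^{\tau\bL^0}$ is $f\mapsto\rme^{-\nu\tau}(\rme^{\rmi(1-\rme^{-\tau})\Delta}f)(\rme^{-\tau/2}\,\cdot\,)$, and the second is its conjugate. This semigroup is strongly continuous. For $n\ge0$ and $\Re\lambda>-\sigma$ it satisfies
\begin{equation}\label{eq:free}
|S(\tau)f|_n=\rme^{-(\sigma+n/2)\tau}|f|_n,\qquad
|(\lambda-\bL^0)^{-1}f|_n\le\frac{|f|_n}{\Re\lambda+\sigma+n/2}.
\end{equation}
A distributional solution $f\in\cW^0$ of $\bL^0f=\lambda f$ satisfies $S(\tau)f=\rme^{\lambda\tau}f$, and so vanishes if $\Re\lambda>-\sigma$. The generator therefore has its maximal domain.

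\paragraph{Step 1: essential spectrum.}
Let $n\ge n_0$ and let $\chi$ be the Fourier projection onto a ball $|\xi|\le K_0$. The operator $\cV\chi$ is compact on $\cW^n$, as in the proof of Lemma~\ref{lem:continuity}, because $\xi\mapsto V\rme^{\rmi y\cdot\xi}$ is continuous with values in $\cW^n$. Since $|(1-\chi)f|_0\le K_0^{-n}|f|_n$, estimate~\eqref{eq:product} gives $\|\cV(1-\chi)f\|_{\cW^n}\le3C_0|f|_n$ for large $K_0$. Hence
\[
\|\cV(1-\chi)S(\tau)\|\le3C_0\,\rme^{-(\sigma+n/2)\tau}.
\]
The $j$-th term of the Dyson series for the semigroup of $\bL^0+\cV(1-\chi)$ is then bounded by $\rme^{-\sigma\tau}(6C_0/n)^j$. So this semigroup is $O(\rme^{-\sigma\tau})$.

It follows that $\lambda-\bL_D$, and with it $1-\cV(\lambda-\bL^0)^{-1}$, is Fredholm of index zero for $\Re\lambda>-\sigma$. The same holds on radial pairs.

A compact perturbation of the generator does not change the essential growth bound~\cite[Prop.~IV.2.12]{EN}, so that of $\rme^{\tau\bL_D}$ is at most $-\sigma$. By~\cite[Cor.~IV.2.11, Thm.~V.3.1]{EN}, the spectrum in $\{\Re\lambda\ge-\sigma/2\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup decays exponentially on the spectral complement of those with $\Re\lambda\ge0$. It remains to determine the generalized eigenspaces $E_\lambda$ of $\bL_d$ with $\Re\lambda\ge0$.

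\paragraph{Step 2: regularity.}
We use the following standard observation twice.

\begin{Lemma}\label{lem:dense}
Let the Banach space $\mathcal X$ be continuously and densely embedded in $\mathcal Y$, and let $F$ be Fredholm of index zero on both. If $h\in\mathcal Y$ and $Fh\in\mathcal X$, then $h\in\mathcal X$.
\end{Lemma}

\begin{proof}
By density, restriction maps the annihilator of $F\mathcal Y$ injectively into that of $F\mathcal X$. Therefore
\[
\dim\operatorname{coker}_{\mathcal Y}F\le\dim\operatorname{coker}_{\mathcal X}F=\dim\ker_{\mathcal X}F\le\dim\ker_{\mathcal Y}F=\dim\operatorname{coker}_{\mathcal Y}F .
\]
So equality holds throughout. Then $Fh$ is annihilated by every functional that annihilates $F\mathcal X$, which gives $Fh=Fh'$ with $h'\in\mathcal X$. Finally, $h-h'\in\ker_{\mathcal Y}F=\ker_{\mathcal X}F$.
\end{proof}

We apply this to $F=1-\cV(\lambda-\bL^0)^{-1}$ and $h=(\lambda-\bL^0)f$, for which $Fh=(\lambda-\bL_D)f$. By induction along Jordan chains, generalized eigenfunctions in $\mathcal Y$ lie in $\mathcal X$. Taking $\mathcal X=(\cW^{n'})^2$ and $\mathcal Y=(\cW^n)^2$ shows that $E_\lambda\subset(\cW^{n'})^2$ for all $n'\ge n$.

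\paragraph{Step 3: spherical harmonics.}
The space $E_\lambda$ is finite-dimensional and invariant under rotations. It is therefore spanned by pairs with Fourier transform $P(\xi)G(|\xi|)$, where $P$ is harmonic and homogeneous of some degree $\ell$.

By Bochner's relation~\cite[Thm.~IV.3.10]{SW}, such a pair is $Pf$, where $f$ is a constant multiple of the inverse Fourier transform of $G(|\xi|)$ in $\R^D$, $D=d+2\ell$. In polar coordinates, $|f|_n$ in $\R^D$ is a constant multiple of $|Pf|_{n+\ell}$ in $\R^d$. So $f$ lies in all the spaces $\cW^n(\R^D)^2$ by Step~2. By~\eqref{eq:sector}, it is a radial generalized eigenfunction of $\bL_D$ with eigenvalue
\[
\Lambda=\lambda+\ell/2,\qquad \Re\Lambda\ge\ell/2 .
\]

\paragraph{Step 4: uniform bounds on $\ell$ and $\Lambda$.}
In this step all constants depend only on $p$. Let $f\neq0$ be a radial eigenfunction as in Step~3, so that $f=(\Lambda-\bL^0)^{-1}\cV f$.

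For $n=0$, \eqref{eq:product} and~\eqref{eq:free} give $\Re\Lambda\le C_0$. Hence $\ell\le2C_0$, and $\rho\le2$ for large $d$. For $n=n_0$ they give $\frac{n_0}2|f|_{n_0}\le2C_0|f|_{n_0}+C|f|_0$. Thus $|f|_{n_0}\le C|f|_0$, and so $|f|_2\le C|f|_0$.

A radial function in $\R^D$ satisfies
\[
(\partial_sf)(y)=d\int_0^1t^{D-1}(\Delta f)(ty)\,dt .
\]
Since $|\cdot|_0$ is invariant under dilations and $d\le D$, we obtain $|\partial_sf|_0\le|f|_2\le C|f|_0$.

The entries of $\cV$ converge in $\cA$ as $d\to\infty$. We can therefore choose a matrix $\cV^\flat$, independent of $d$, whose entries have Laplace densities in $C_c^\infty(0,\infty)$ and which satisfies $|(\cV-\cV^\flat)f|_0\le\frac\sigma2|f|_0$ for large $d$. With $g=\cV^\flat f$, estimate~\eqref{eq:free} yields
\[
|f|_0\le2\,|(\Lambda-\bL^0)^{-1}g|_0 .
\]
The entries of $s\cV^\flat$ and $s\partial_s\cV^\flat$ belong to $\cA$, and
\[
\tfrac12y\cdot\nabla g=(s\partial_s\cV^\flat)f+(s\cV^\flat)\,\partial_sf .
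\]
Together with $|g|_2\le C(|f|_2+|f|_0)$, this gives $|\bL^0g|_0\le C|f|_0$. The identity
\[
\Lambda(\Lambda-\bL^0)^{-1}g=g+(\Lambda-\bL^0)^{-1}\bL^0g
\]
now shows that $|\Lambda|\,|f|_0\le K|f|_0$ with a constant $K=K(p)>1$.

\paragraph{Step 5: conclusion.}
Take $d$ so large that Lemma~\ref{lem:continuity} and Proposition~\ref{prop:sectors} apply with this $K$ and with $\ell_0\ge2C_0$.

By~\eqref{eq:embedding}, $\mathcal X=\cA^2$ embeds in the space $\mathcal Y$ of radial pairs in $\cW^{n_0}(\R^D)$. The embedding is dense. Indeed, the closure of $\cA$ contains all Gaussians $\rme^{-ks}$, $k>0$, and a functional that annihilates them vanishes by uniqueness of the Laplace transform.

Since $\bL^0$ has its maximal domain, $(\Lambda-\bL^0)^{-1}$ restricts to $(\Lambda-L_\rho^0)^{-1}$ on $\mathcal X$. So $F=1-\cV(\Lambda-\bL^0)^{-1}$ is Fredholm of index zero on $\mathcal X$ by Lemma~\ref{lem:continuity}, and on $\mathcal Y$ by Step~1. By Step~2, the generalized eigenfunctions $f$ of Step~3 lie in $\cA^2$.

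Proposition~\ref{prop:sectors} leaves only $(\ell,\Lambda)=(0,0)$, $(0,1)$ and $(1,1)$, each algebraically simple. These give $\lambda=0$, $1$ and $\frac12$, with the eigenfunctions $\rmi W$, $\nu W+sW'$ and $y_jW'=d\,\partial_{y_j}W$. All of them belong to $\cW^n(\R^d)$ by Theorem~\ref{thm:profile} and~\eqref{eq:embedding}. The decay estimate follows from Step~1.\hfill$\square$

\subsection{Proof of Theorem~\ref{thm:nonlinear}}\label{app:nonlinear}
All norms are those of the real Banach space $\cW^n(\R^d)$. For $U=W+v$, equation~\eqref{eq:similarity} reads $\partial_\tau v=\bL v+Q(v)$. Here $Q$ is a polynomial map with $Q(0)=0$ and
\[
\|Q(v)-Q(v')\|\le C(\|v\|+\|v'\|)\|v-v'\|
\]
on the unit ball. By Theorem~\ref{thm:spectral}, $\|\rme^{\tau\bL}(1-\Pi)\|\le C\rme^{-\delta\tau}$ and $\|\rme^{-\tau\bL}\Pi\|\le C$ for $\tau\ge0$.

For small $f\in\ker\Pi$, the equation
\[
v(\tau)=\rme^{\tau\bL}f+\int_0^\tau\rme^{(\tau-\tau')\bL}(1-\Pi)Q(v(\tau'))\,d\tau'-\int_\tau^\infty\rme^{(\tau-\tau')\bL}\,\Pi\, Q(v(\tau'))\,d\tau'
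\]
is a contraction in the norm $\sup_{\tau\ge0}\rme^{\delta\tau}\|v(\tau)\|$, on a ball of radius $2C\|f\|$. Its fixed point solves the evolution equation and satisfies
\begin{equation}\label{eq:manifold}
\|v(\tau)\|\le2C\rme^{-\delta\tau}\|f\|,\qquad v(0)=f+\Theta(f),
\end{equation}
where $\Theta$ is continuous with values in $\Ran\Pi$ and $\|\Theta(f)\|\le C'\|f\|^2$.

It remains to choose the symmetry parameters so that the data take the form~\eqref{eq:manifold}. For small $\gamma=(T-1,\vartheta,x_0)\in\R^{d+2}$ set
\[
v_\gamma(y)\coloneqq\rme^{-\rmi\vartheta}\,T^{\nu}u_0(x_0+\sqrt T\,y)-W(y).
\]
Dilations and translations are strongly continuous on $\cW^n$, so $v_\gamma$ is continuous in $\gamma$. Since $\nabla W$ and $y\cdot\nabla W$ belong to $\cW^n$,
\[
v_\gamma=J\gamma+o(|\gamma|)+O(\eta),\qquad
J\gamma\coloneqq(T-1)\big(\nu W+\tfrac12y\cdot\nabla W\big)-\rmi\vartheta W+x_0\cdot\nabla W .
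\]
By Theorem~\ref{thm:spectral}, $J$ is an isomorphism onto $\Ran\Pi$. For small $\gamma$ and $\eta$, the continuous map
\[
\gamma\mapsto\gamma-J^{-1}\big(\Pi v_\gamma-\Theta((1-\Pi)v_\gamma)\big)
\]
is therefore bounded by $\frac12|\gamma|+C''\eta$. By Brouwer's theorem it has a fixed point with $|\gamma|\le2C''\eta$.

For this $\gamma$ we have $v_\gamma=f+\Theta(f)$ with $f=(1-\Pi)v_\gamma=O(\eta)$. Let $v$ be the corresponding solution in~\eqref{eq:manifold}. Then
\[
u(t,x)=\rme^{\rmi\vartheta}(T-t)^{-\nu}\,(W+v)\Big(\log\frac T{T-t},\ \frac{x-x_0}{\sqrt{T-t}}\Big)
\]
solves~\eqref{NLS} on $[0,T)$ with $u(0)=u_0$, and~\eqref{eq:manifold} gives the asserted estimate.\hfill$\square$

\end{document}
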